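# The mountain pass geometry suffices: a proof of the de Figueiredo–Lions–Nussbaum existence conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet problem for $-\Delta_pu=\omega(x)f(u)$ in a bounded Lipschitz domain, where $1<p<\infty$, $\omega$ is a positive Lipschitz weight and $f$ is continuous with subcritical growth. We prove that the mountain pass geometry alone produces a solution. No Palais–Smale, Ambrosetti–Rabinowitz or monotonicity condition is needed, and the domain need not be convex. For $p=2$ this proves the 1982 conjecture of de Figueiredo, Lions and Nussbaum that a subcritical nonlinearity crossing the first eigenvalue always gives a positive solution. We also show that a priori bounds can fail under these hypotheses, and that existence can fail if $f$ depends in a general way on $x$ or on $|\nabla u|$.

## 1. Introduction

Bueno, Ercole, Ferreira and Zumpano [BEFZ] study positive solutions of $-\Delta_pu=\omega(x)f(u,|\nabla u|)$. The question they single out is how the crossing of eigenvalues by the nonlinearity determines the solutions when no particular asymptotic behaviour is imposed. Its basic case is a conjecture of de Figueiredo, Lions and Nussbaum [FLN]; see also [L] and the account in [H].

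**Conjecture.** *Let $\Omega\subset\mathbb R^N$, $N\ge3$, be a smooth bounded domain. Let $f$ be locally Lipschitz, with $f(0)=0$ and*
$$\limsup_{s\to0^+}\frac{f(s)}s<\lambda_1<\liminf_{s\to\infty}\frac{f(s)}s,\qquad \lim_{s\to\infty}\frac{f(s)}{s^{(N+2)/(N-2)}}=0.\tag{1.1}$$
*Then $-\Delta u=f(u)$ in $\Omega$, $u=0$ on $\partial\Omega$, has a positive solution.*

### Previous results

To our knowledge, all earlier results need further hypotheses or leave out an exceptional set of parameters.

* **A priori bounds.** The bounds of [FLN] use moving planes near the boundary, which requires, for instance, that $\Omega$ be convex or that $f(s)s^{-(N+2)/(N-2)}$ be nonincreasing. With $F'=f$, they also assume
$$\limsup_{s\to\infty}\frac{sf(s)-\theta F(s)}{s^2f(s)^{2/N}}\le0\quad\text{for some }\theta<\frac{2N}{N-2}.\tag{1.2}$$
The existence theorems of [FLN, L] likewise restrict either $\Omega$ or $f$. See [CP] for other nonlinearities and [AC, DP] for the $p$-Laplacian in convex domains. Blow-up arguments [GS, R] need $f$ to behave like a power.
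* **Variational compactness.** One assumes the Ambrosetti–Rabinowitz condition [AR] or a substitute: a lower bound on $sf-pF$ [CM, H], monotonicity of $f(s)/s^{p-1}$ [MS], or regular variation [CuP].
* **The monotonicity trick.** Without such conditions, Struwe's method solves superlinear problems $-\Delta u=\lambda f(x,u)$ for *almost every* $\lambda>0$ [J, SZ].

### Results

Throughout, $N\ge2$, $1<p<\infty$, $\Omega\subset\mathbb R^N$ is a bounded Lipschitz domain, and $\omega$ is Lipschitz and positive on $\overline\Omega$. The function $f:[0,\infty)\to\mathbb R$ is continuous, $f(0)\ge0$, and as $s\to\infty$,
$$f(s)=o(s^{p^*-1})\ \text{ if }p<N,\qquad \log(1+|f(s)|)=o(s^{N/(N-1)})\ \text{ if }p=N.\tag{G}$$
Here $p^*=Np/(N-p)$. For $p>N$, condition (G) is empty.

Put $f(s)=f(0)$ for $s<0$ and $F(s)=\int_0^sf$. On $X=W_0^{1,p}(\Omega)$, with norm $\|u\|=\|\nabla u\|_p$, define
$$J(u)=\int_\Omega\frac1p|\nabla u|^p-\omega F(u).$$
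The critical points of $J$ are the weak solutions of
$$-\Delta_pu=\omega(x)f(u),\quad u\ge0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.\tag{1.3}$$
They are bounded, by Moser iteration as in [GV]. If $f(s)\ge-Cs^{p-1}$ for small $s>0$, nonzero solutions are positive [Va].

**Theorem 1.** *Suppose there are a bounded open set $O\subset X$ and points $u_0\in O$, $u_1\notin\overline O$ such that*
$$b:=\inf_{\partial O}J>\max\{J(u_0),J(u_1)\}.$$
*Then (1.3) has a solution $u$ with $J(u)\ge b$.*

The growth bound (G) is the only assumption at infinity. By Pohozaev's identity, $o$ cannot be replaced by $O$ when $p<N$.

Let $\lambda_1=\min_{u\ne0}\|u\|^p/\int\omega|u|^p$.

**Corollary 2.**

(a) *If $u_0$ is a local minimizer of $J$ and $J(u_1)\le J(u_0)$ for some $u_1\ne u_0$, then (1.3) has a solution other than $u_0$.*

(b) *Suppose $f(0)=0$ and*
$$\limsup_{s\to0^+}\frac{pF(s)}{s^p}<\lambda_1<\liminf_{s\to\infty}\frac{pF(s)}{s^p}.$$
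*Then (1.3) has a nonzero solution. In particular, the Conjecture is true.*

For example, if $f(s)=o(s^{p-1})$ at $0$ and $F(s)/s^p\to\infty$, then $-\Delta_pu=\lambda\omega f(u)$ has a positive solution for *every* $\lambda>0$.

Gradient terms of natural growth can be included. Let $\beta\ge0$ be continuous and $B(s)=\int_0^s\beta$. The Kazdan–Kramer substitution $v=\int_0^ue^{B/(p-1)}$ turns $-\Delta_pu=\beta(u)|\nabla u|^p+\omega f(u)$ into $-\Delta_pv=\omega e^{B(u)}f(u)$. Theorem 1 applies whenever the new nonlinearity satisfies (G). The model equation $-\Delta_pu=\lambda u^{q-1}(1+|\nabla u|^p)$ of [BEFZ] has this form.

The next theorem shows that three natural strengthenings of the Conjecture are false.

**Theorem 3.** *Let $\Omega$ be the unit ball of $\mathbb R^N$, $N\ge3$, with zero Dirichlet data.*

(a) *There is an increasing, locally Lipschitz $f$ satisfying (1.1), with $f(s)/s\to\infty$, such that the positive solutions of $-\Delta u=f(u)$ form an unbounded subset of $L^\infty$.*

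(b) *Let $\frac N{N-2}<q<\frac{N+2}{N-2}$. There are locally Lipschitz functions $f_1(x,s)$ and $f_2(s,t)$, both lying between two positive multiples of $s^q$, such that neither $-\Delta u=f_1(x,u)$ nor $-\Delta u=f_2(u,|\nabla u|)$ has a positive solution.*

By (a), condition (1.2) cannot be deleted from the a priori bound of [FLN]. By (b), "almost every $\lambda$" cannot be improved to "every $\lambda$" for general $f(x,u)$.

### Method

We enlarge $f$ near infinity and obtain approximate solutions of bounded energy and Morse index at most one. Such a solution is stable outside one small ball. There we use the universal estimates for stable solutions of Cabré, Figalli, Ros-Oton and Serra [CFRS], extended to $p\neq2$ in [CMS]. A Rellich identity shows that a thin boundary layer of the stable region carries only a small fraction of $\int|\nabla u|^p$. This replaces moving planes. On the remaining ball, a local Pohozaev identity bounds $\int|\nabla u|^p$ by the energy.

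It follows that the approximate solutions either stay bounded in $X$ or tend to infinity locally uniformly. In the second case they are arbitrarily large supersolutions of (1.3), and the mountain pass argument can be run underneath one of them.

Morse index bounds have been used for compactness with power-like nonlinearities [BL, FY]. They were combined with [CFRS] for supercritical problems in [FZ].

## 2. The key estimate

By the approximation theorem of Nečas (see [Ve, Theorem 1.12]), there are smooth domains $\Omega_k\Subset\Omega$ that exhaust $\Omega$, have uniformly bounded Lipschitz character, and have a common transversal vector field. Thus there are $Z\in C_c^\infty(\mathbb R^N;\mathbb R^N)$ and $L\ge1$ such that, for all $k$, all $y\in\partial\Omega_k$ and all $r>0$,
$$Z(y)\cdot\nu(y)\ge1,\qquad |B_r(y)\setminus\Omega_k|\ge r^N/L,\qquad \mathcal H^{N-1}(B_r(y)\cap\partial\Omega_k)\le Lr^{N-1}.\tag{2.1}$$
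Here $\nu$ is the outer normal. Enlarging $L$, choose $\omega_k\in C^\infty(\mathbb R^N)$ with $\omega_k\to\omega$ uniformly on $\Omega$, $1/L\le\omega_k\le L$ and $|\nabla\omega_k|\le L$. Functions in $W_0^{1,p}(\Omega_k)$ are extended by zero.

For $\varepsilon\in[0,1]$, a bounded weight $\varpi$, and a continuous $h$ with $H(s)=\int_0^sh$, set
$$I[\varepsilon,\varpi,h](u)=\int_\Omega\frac{V^p-\varepsilon^p}p-\varpi H(u),\qquad V=(\varepsilon^2+|\nabla u|^2)^{1/2}.$$
For $\varepsilon>0$ and smooth $h$, consider solutions $u\in C^\infty(\overline{\Omega_k})$ of
$$-\operatorname{div}(V^{p-2}\nabla u)=\omega_kh(u),\quad u\ge0\ \text{ in }\Omega_k,\qquad u=0\ \text{ on }\partial\Omega_k.\tag{2.2}$$
The second variation is
$$Q_u(\phi)=\int \mathsf M\nabla\phi\cdot\nabla\phi-\omega_kh'(u)\phi^2,\qquad \mathsf M=V^{p-2}\Big(\mathrm{Id}+(p-2)\frac{\nabla u\otimes\nabla u}{V^2}\Big).$$
The eigenvalues of $V^{2-p}\mathsf M$ lie between $1$ and $p-1$. We call $u$ *stable* in a ball $B$ if $Q_u\ge0$ on $C_c^\infty(B)$. We say $u$ has *index at most one* if $Q_u$ is not negative definite on any two-dimensional subspace of $C_c^\infty(\Omega_k)$.

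Put $\sigma=\min\{1,p-1\}$.

**Proposition 4.** *Let $\Lambda\ge0$. There are a compact set $K\subset\Omega$ and a constant $C$, depending only on $N,p,\Omega,Z,L,\Lambda$, with the following property. Let $k\geq1$, $0<\varepsilon\le1$, and let $h\ge-\Lambda$ be smooth. Let $u$ be a solution of (2.2) of index at most one, and put*
$$E=I[\varepsilon,\omega_k,h](u),\qquad m=1+\|u\|_{L^\sigma(K)}.$$
*Then*
$$\int|\nabla u|^p\le C\Big(|E|+m^p+\max_{[0,Cm]}|H|\Big).\tag{2.3}$$

No growth condition on $h$ is required here.

## 3. Proof of Proposition 4

Write $D=\Omega_k$ and $d(x)=\operatorname{dist}(x,\partial D)$, and in this section write $\omega$ for $\omega_k$. The average over a set $B$ is denoted by $\langle\cdot\rangle_B$. Constants depend only on the data listed in Proposition 4 and on their subscripts. Set
$$a=V^{p-2}\nabla u,\qquad R=\omega h(u)\ge-C,\qquad U=1+V^p,\qquad A=\int_DU+|H(u)|.$$
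Since $a\cdot\nabla u=V^p-\varepsilon^2V^{p-2}$ and $\varepsilon\le\min\{1,V\}$, for every $t>0$ we have
$$|a|\le V^{p-1},\qquad (1-t)V^p-C_t\le a\cdot\nabla u\le V^p.\tag{3.1}$$
Also $|H(u)|\le H(u)+2\Lambda u$. The definition of $E$ and Poincaré's inequality therefore give
$$A\le C\Big(1+|E|+\int_DV^p\Big).\tag{3.2}$$

Let $e=(V^p-\varepsilon^p)/p-\omega H(u)$. For a smooth vector field $\xi$, integrating $\operatorname{div}(e\xi-(\xi\cdot\nabla u)a)$ gives the Rellich–Pohozaev identity
$$\int_De\operatorname{div}\xi-V^{p-2}D\xi\,\nabla u\cdot\nabla u-H(u)\,\xi\cdot\nabla\omega=\int_{\partial D}(e-a\cdot\nabla u)\,\xi\cdot\nu.\tag{3.3}$$
On $\partial D$ we have $H(u)=0$, so $a\cdot\nabla u-e\ge cV^p-C$ by (3.1). Taking $\xi=Z$ yields
$$\int_{\partial D}V^p\le C(1+A).\tag{3.4}$$

### 3.1. Stable balls

The following lemma adapts estimates of [CFRS, CMS]. It uses the test function of Sternberg and Zumbrun [StZ].

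**Lemma 5.** *If $u$ is stable in $B_{4r}\subset D$ and $0<\tau<1$, then*
$$\big\langle U+r|\nabla H(u)|\big\rangle_{B_r}\le C_\tau\langle U^\tau\rangle_{B_{4r}}^{1/\tau}.$$

*Proof.* We first show that for every ball $B_{2\rho}\subset B_{4r}$, with any centre,
$$\int_{B_\rho}|\nabla U|+|\nabla H(u)|\le\frac{CW}\rho,\qquad W:=\int_{B_{2\rho}}U.\tag{3.5}$$

Let $w=|\nabla u|$. At a point where $w>0$, take orthonormal coordinates whose last axis points along $\nabla u$, and put
$$T^2=\sum_{j<N}|\nabla u_j|^2,\qquad \Delta'u=\sum_{j<N}u_{jj},\qquad \gamma=1+(p-2)\frac{w^2}{V^2}.$$
Subscripts denote derivatives. At this point $\nabla w=\nabla u_N$ and
$$-R=V^{p-2}(\gamma u_{NN}+\Delta'u).\tag{3.6}$$
On $\{w=0\}$ we have $D^2u=0$ almost everywhere, and we put $T=0$.

Take $\eta\in C_c^\infty(B_{2\rho})$ with $0\le\eta\le1$, $\eta=1$ on $B_\rho$ and $|\nabla\eta|\le C/\rho$. Define
$$\Theta=\int V^{p-2}T^2\eta^2,\qquad\Gamma=\int|R|\,w\,\eta^2.$$
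Differentiating (2.2) gives $-\operatorname{div}(\mathsf M\nabla u_j)=\omega h'(u)u_j+h(u)\partial_j\omega$. Multiply by $u_j\eta^2$, sum over $j$, integrate, and combine the result with $Q_u(w\eta)\ge0$. The terms containing $h'$ and the mixed terms cancel, leaving
$$\int\Big(\sum_j\mathsf M\nabla u_j\cdot\nabla u_j-\mathsf M\nabla w\cdot\nabla w\Big)\eta^2\le\int w^2\,\mathsf M\nabla\eta\cdot\nabla\eta+h(u)\,\nabla\omega\cdot\nabla u\,\eta^2.$$
The bracket equals $\sum_{j<N}\mathsf M\nabla u_j\cdot\nabla u_j\ge cV^{p-2}T^2$. Hence
$$\Theta\le CW\rho^{-2}+C\Gamma.\tag{3.7}$$

Next let $\psi(w)=w^2V^{p-2}-(V^p-\varepsilon^p)/p$. Then $\psi(0)=0$ and $\psi'=\gamma wV^{p-2}$, so $0\le\psi\le w^2V^{p-2}$. The field $Y=\psi(w)\nabla u/w$ is $C^1$, satisfies $|Y|\le V^p$, and has divergence $\psi'u_{NN}+(\psi/w)\Delta'u$. By (3.6),
$$|Rw+\operatorname{div}Y|\le CV^{p-1}T.$$
Multiply by $\eta^2$ and integrate by parts. Since $|R|\le R+C$ and $\rho\le C$, we obtain
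$$\Gamma\le CW/\rho+CW^{1/2}\Theta^{1/2}.$$
Together with (3.7) and Young's inequality, this gives $\Gamma\le CW/\rho$ and $\Theta\le CW/\rho^2$. Now $|\nabla H(u)|\le C|R|w$, and (3.6) gives $|\nabla U|\le C(V^{p-1}T+|R|w)$. This proves (3.5).

By (3.5) and the Sobolev inequality,
$$\langle U^{N/(N-1)}\rangle_{B_\rho}^{(N-1)/N}\le C\langle U\rangle_{B_{2\rho}}.$$
Interpolating between the exponents $\tau$ and $N/(N-1)$, we find for every $t>0$
$$\langle U\rangle_{B_\rho}\le t\langle U\rangle_{B_{2\rho}}+C_{t,\tau}\,\rho^{-N/\tau}\|U\|_{L^\tau(B_{4r})}.\tag{3.8}$$
Let $S<\infty$ be the supremum of $\rho^{N/\tau}\langle U\rangle_{B_\rho(y)}$ over all balls with $B_{2\rho}(y)\subset B_{4r}$. Cover such a ball $B_\rho(y)$ by $C(N)$ balls $B_{\rho/4}(z)$ with $z\in B_\rho(y)$, and apply (3.8) to each. Since $B_\rho(z)\subset B_{4r}$, we get
$$S\le C_\tau tS+C_{t,\tau}\|U\|_{L^\tau(B_{4r})}.$$
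Choosing $t$ small gives $\langle U\rangle_{B_{2r}}\le C_\tau\langle U^\tau\rangle_{B_{4r}}^{1/\tau}$. Combine this with (3.5) for $\rho=r$. ∎

### 3.2. The boundary layer

Stability is not used in this subsection. For $x\in D$ and $\delta>0$ define
$$\mu(x)=1+\frac1{d(x)}\inf_{B_{d(x)/4}(x)}u,$$
$$K_\delta=\{z\in\Omega:\operatorname{dist}(z,\partial\Omega)\ge\delta/2\},\qquad m_\delta=1+\|u\|_{L^\sigma(K_\delta)}.$$

**Lemma 6.** *Let $\tau=\sigma/(\sigma+p)$. Then*
$$\langle U^\tau\rangle^{1/\tau}_{B_{d(x)/4}(x)}\le C\mu(x)^p\quad\text{for all }x\in D,\tag{3.9}$$
$$\int_D\mu^p\le C\delta A+C_\delta m_\delta^p\quad\text{for all }\delta\in(0,1).\tag{3.10}$$

*Proof.* Let $B_\rho\subset\mathbb R^N$ be any ball with $\rho\le2\operatorname{diam}\Omega$, let $\eta$ be a cutoff as above, and let $t\ge\rho/2$. Multiply (2.2) by $(u+t)^{1-p}\eta^p$ and integrate over $D$, keeping the boundary term. By (3.1), the bound $R\ge-C$ and Young's inequality,
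$$\int_{D\cap B_\rho}\frac U{(u+t)^p}\le C\rho^{N-p}+Ct^{1-p}\int_{\partial D\cap B_{2\rho}}V^{p-1}.\tag{3.11}$$
The same structure conditions allow us to use Trudinger's weak Harnack inequality [T]:
$$\langle(u+\rho)^\sigma\rangle_{B_\rho}^{1/\sigma}\le C\inf_{B_\rho}(u+\rho)\qquad\text{if }B_{4\rho}\subset D.\tag{3.12}$$

Centre the ball at $x$ and take $t=\rho=d(x)/4$. Then (3.11) has no boundary term, and Hölder's inequality gives
$$\langle U^\tau\rangle_{B_\rho}^{1/\tau}\le\Big\langle\frac U{(u+\rho)^p}\Big\rangle_{B_\rho}\langle(u+\rho)^\sigma\rangle_{B_\rho}^{p/\sigma}\le C\mu(x)^p.$$
This is (3.9).

For (3.10), write $d=d(x)$ and put
$$\beta(x)=d^{1-N}\int_{\partial D\cap B_{4d}(x)}V^p.$$
Apply (3.11) on $B_{2d}(x)$ with $t=d(1+\beta(x))^{1/p}$. By Hölder's inequality and (2.1), the boundary term is at most $Cd^{N-p}$. So $\ell=\log(1+u/t)$, extended by zero, satisfies
$$\int_{B_{2d}(x)}|\nabla\ell|^p\le Cd^{N-p}.$$
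By (2.1), $\ell$ vanishes on a fixed fraction of $B_{2d}(x)$. Poincaré's inequality gives $\langle\ell^p\rangle_{B_{2d}(x)}\le C$. Hence $\inf_{B_{d/4}(x)}u\le Ct$, that is,
$$\mu(x)^p\le C(1+\beta(x)).$$
By Fubini's theorem and (3.4),
$$\int_{\{d<\delta\}}\beta\le C\int_{\partial D}V^p(y)\int_{B_{4\delta}(y)}|x-y|^{1-N}dx\,d\mathcal H^{N-1}(y)\le C\delta(1+A).$$
If $d(x)\ge\delta$, then $B_{d(x)/4}(x)\subset K_\delta$, so $\mu(x)\le C_\delta m_\delta$. This proves (3.10). ∎

### 3.3. Conclusion of the proof

**Step 1: isolating the instability.** Let $0<\kappa\le1/100$ and $r(x)=\kappa d(x)$. Call $x\in D$ *good* if $u$ is stable in $B_{4r(x)}(x)$, and *bad* otherwise. Let $x_0$ be a bad point, or any point of $D$ if none is bad.

Since the index is at most one, $u$ cannot be unstable in two disjoint balls. So every bad $x$ satisfies
$$|x-x_0|\le4r(x)+4r(x_0)\le8r(x_0)+4\kappa|x-x_0|,$$
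and hence $|x-x_0|<9r(x_0)$. Put
$$\rho=10r(x_0),\quad B=B_\rho(x_0),\quad 2B=B_{2\rho}(x_0),\quad G=D\setminus B,\quad A_G=\int_GU+|H(u)|.$$
On $2B$ we have $\frac45d(x_0)\le d\le\frac65d(x_0)$. Fix $\eta\in C_c^\infty(2B)$ with $0\le\eta\le1$, $\eta=1$ on $B$ and $|\nabla\eta|\le C/\rho$.

Apply (3.3) with $\xi=\eta(x)(x-x_0)$. We have $|D\xi|\le C$ everywhere and $D\xi=\mathrm{Id}$ on $B$. Therefore
$$\int_Ba\cdot\nabla u\le N\int_Be+C\rho A+CA_G\le N|E|+C\rho A+CA_G.$$
With (3.1) and (3.2), this gives $A\le C_0(1+|E|+A_G+\kappa A)$, where $C_0$ does not depend on $\kappa$. Fix $\kappa$ so that also $C_0\kappa\le1/2$. Then
$$A\le C(1+|E|+A_G).\tag{3.13}$$

**Step 2: the gradient on $G$.** At every good point $x$, Lemma 5 and (3.9) give
$$\big\langle U+d\,|\nabla H(u)|\big\rangle_{B_{r(x)}(x)}\le C\mu(x)^p.$$
Integrate this over $x\in D\setminus B_{9r(x_0)}(x_0)$. If $y\in G$ and $|x-y|<r(y)/2$, then $x$ lies in this set, $y\in B_{r(x)}(x)$, and $r(x)\le2r(y)$. Fubini's theorem therefore gives
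$$\int_GU+P\le C\int_D\mu^p,\qquad\text{where }P:=\int_Gd\,|\nabla H(u)|.\tag{3.14}$$

**Step 3: the potential on $G$.** Let
$$\widetilde H=(1-\eta)H(u)+\eta\,\langle H(u)\rangle_{2B\setminus B}.$$
Poincaré's inequality on the annulus $2B\setminus B$ yields
$$\int_Dd\,|\nabla\widetilde H|+\int_G|H(u)-\widetilde H|\le CP.\tag{3.15}$$
For almost every $x\in D$ we have $\nabla d(x)=-\nu(y)$, where $y$ is the nearest boundary point. So $\operatorname{div}(-dZ)\ge1-Cd$ by (2.1). Multiply by $|\widetilde H|$ and integrate by parts. For some $\delta_0\in(0,1)$ depending only on the data, we obtain
$$\int_D|\widetilde H|\le CP+C\int_{\{d\ge\delta_0\}}|\widetilde H|.\tag{3.16}$$

Let $\delta\le\delta_0$. Cover $\{d\ge\delta_0\}$ by at most $C$ balls $B'=B_{d(x)/2}(x)$ with $d(x)\ge\delta_0$. Each lies in $K_\delta$. If $B'$ meets $2B$, then $\frac45d(x_0)\le\frac32d(x)$, so $2\rho\le d(x_0)/5$ is at most $3/4$ of the radius of $B'$. In all cases, therefore, $|B'\setminus2B|\ge|B'|/4$.

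By Chebyshev's inequality, $u\le Cm_\delta$ on a subset of $B'\setminus2B$ of measure at least $|B'|/8$. On this subset $\widetilde H=H(u)$. Poincaré's inequality on $B'$ and (3.15) now give
$$\int_{B'}|\widetilde H|\le CP+C\max_{[0,Cm_\delta]}|H|.$$
Combining this with (3.14)–(3.16) and (3.10), we find
$$A_G\le C\delta A+C_\delta m_\delta^p+C\max_{[0,Cm_\delta]}|H|.$$
Insert this in (3.13) and fix $\delta$ so small that the term $C\delta A$ can be absorbed. Proposition 4 follows with $K=K_\delta$. ∎

## 4. Proof of Theorem 1 and Corollary 2

By density and the continuity of $J$, we may assume in Theorem 1 that $u_0,u_1\in C_c^\infty(\Omega)$.

### 4.1. Two lemmas

**Lemma 7.** *Suppose $\bar u\in W^{1,p}(\Omega)\cap L^\infty(\Omega)$ satisfies $\bar u\ge\max\{0,u_0,u_1\}$ and $-\Delta_p\bar u\ge\omega f(\bar u)$ weakly. Then the conclusion of Theorem 1 holds.*

*Proof.* Let $\tilde J$ be the functional with nonlinearity $\omega(x)f(\min\{s,\bar u(x)\})$. This nonlinearity is bounded, so $\tilde J$ is coercive and satisfies the Palais–Smale condition.

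The map $\Pi v=\min\{v,\bar u\}$ is continuous on $X$ and fixes $u_0$ and $u_1$. With $z=(v-\bar u)^+\in X$, convexity gives
$$\tilde J(v)-J(\Pi v)\ge\int|\nabla\bar u|^{p-2}\nabla\bar u\cdot\nabla z-\omega f(\bar u)z\ge0.$$
The image under $\Pi$ of any path from $u_0$ to $u_1$ meets $\partial O$. So the maximum of $\tilde J$ on the path is at least $b$, whereas $\tilde J(u_i)=J(u_i)<b$.

The mountain pass theorem [AR] gives a critical point $u$ of $\tilde J$ with $\tilde J(u)\ge b$. Testing its equation and the inequality for $\bar u$ with $(u-\bar u)^+$ shows that $u\le\bar u$. Hence $u$ is a critical point of $J$, and $J(u)=\tilde J(u)\geq b$. ∎

**Lemma 8.** *Let $\varepsilon_j\to\varepsilon$ in $[0,1]$, let $\varpi_j\to\varpi$ in $L^\infty(\Omega)$, and let continuous functions $h_j$ converge to $h$ locally uniformly. Assume $|h_j(s)|\le g(|s|)$ for a nondecreasing $g$ satisfying (G). Put $I_j=I[\varepsilon_j,\varpi_j,h_j]$ and $I=I[\varepsilon,\varpi,h]$.*

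(i) *$I_j\to I$ uniformly on bounded subsets of $X$.*

(ii) *Let $X_j\subset X_\infty$ be closed subspaces of $X$ with $\operatorname{dist}(\phi,X_j)\to0$ for each $\phi\in X_\infty$. Every bounded sequence of critical points $z_j$ of $I_j|_{X_j}$ has a subsequence converging strongly to a critical point of $I|_{X_\infty}$.*

*Proof.* Let $z_j\rightharpoonup z$ in $X$. Put $r=(p^*)'$ if $p<N$, and $r=2$ otherwise. By (G) and the Sobolev, Trudinger or Morrey embedding, the functions $|h_j(z_j)|^r$ and $|H_j(z_j)|$ are equi-integrable. Vitali's theorem gives $h_j(z_j)\to h(z)$ in $L^r\subset X^*$ and $H_j(z_j)\to H(z)$ in $L^1$. This proves (i) for the potential terms, by weak compactness. For the gradient terms it is elementary.

For (ii), assume $z_j\rightharpoonup z\in X_\infty$ and choose $y_j\in X_j$ with $y_j\to z$. Convexity and the equation for $z_j$ give
$$\frac1p\int(\varepsilon_j^2+|\nabla y_j|^2)^{p/2}-(\varepsilon_j^2+|\nabla z_j|^2)^{p/2}\ge\int\varpi_jh_j(z_j)(y_j-z_j)\to0.$$
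Thus $(\varepsilon_j,\nabla z_j)$ converges to $(\varepsilon,\nabla z)$ weakly in $L^p(\Omega;\mathbb R^{N+1})$, and the norms converge. By uniform convexity the convergence is strong. We can therefore pass to the limit in the equation. ∎

We also use the standard Morse index estimate for the mountain pass theorem, in finite dimensions only [LS], [Gh, Chapter 10]. It says that a smooth function on $\mathbb R^n$ with the mountain pass geometry and the Palais–Smale property has a critical point of Morse index at most one at the mountain pass level.

### 4.2. Proof of Theorem 1

If $f(M)\le0$ for some $M\ge\max_i\|u_i\|_\infty$, apply Lemma 7 with $\bar u=M$. We may therefore assume that $f>0$ near infinity. Then $f\ge-\Lambda$ for some $\Lambda\geq 0$.

**Step 1: enlarging $f$.** Fix $\theta>p$, with $\theta<p^*$ if $p<N$. Let $\zeta\in C_c^\infty(1,2)$ be a probability density. For $s\ge1$ put
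$$g(s)=s^{\theta-1}\int_1^2\zeta(t)\max_{1\le y\le st}\frac{1+|f(y)|}{y^{\theta-1}}\,dt.$$
Then $g$ is smooth, $g\ge1+|f|$, $g$ satisfies (G), and $g(s)/s^{\theta-1}$ is nondecreasing.

Choose continuous functions $f_n$ with $f_n=f$ on $(-\infty,n]$, $f\le f_n\le g$ on $[n,n+1]$, and $f_n=g$ on $[n+1,\infty)$. Let $F_n(s)=\int_0^sf_n$ and $J_n=I[0,\omega,f_n]$. By Lemma 8(i),
$$b_n:=\inf_{\partial O}J_n\to b.$$
Let $\bar c$ be the maximum of $J$ on the segment $[u_0,u_1]$. From now on $n$ is so large that $J_n=J$ on this segment and $b_n>\max_iJ(u_i)$.

**Step 2: solving the enlarged problem.** We claim that $J_n$ has a critical point $v_n$ such that
$$b_n\le J_n(v_n)\le\bar c,\qquad\|v_n\|^p\le C\Big(|J_n(v_n)|+m_n^p+\max_{[0,Cm_n]}|F_n|\Big).\tag{4.1}$$
Here $m_n=1+\|v_n\|_{L^\sigma(K)}$, and $C$ and $K$ come from Proposition 4, so they do not depend on $n$.

Fix $n$. Choose smooth $h_k$ with $0\le h_k-f_n\le1/k$, constant on $(-\infty,-1]$ and equal to $g$ on $[n+2,\infty)$. Then $h_k\ge-\Lambda$, $h_k\ge0$ on $(-\infty,0]$, and each $h_k'$ is bounded below. Moreover $\theta H_k(s)-sh_k(s)\le C_n(1+|s|)$. So $I_k=I[1/k,\omega_k,h_k]$ satisfies
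$$\theta I_k(v)-I_k'(v)v\ge(\theta/p-1)\|v\|^p-C_n(1+\|v\|).\tag{4.2}$$

Fix a large $k$. Take increasing finite-dimensional spaces $X_j\subset C_c^\infty(\Omega_k)$ that contain $u_0,u_1$ and whose union is dense in $C_c^\infty(\Omega_k)$ for the $C^1$ norm. The restriction $I_k|_{X_j}$ is smooth, and it has the Palais–Smale property by (4.2). By Lemma 8(i) it has the mountain pass geometry, with level in $[b_n-\epsilon_k,\bar c+\epsilon_k]$, where $\epsilon_k\to0$ does not depend on $j$.

Let $z_j$ be a critical point of $I_k|_{X_j}$ at this level, with Morse index at most one. By (4.2) and Lemma 8(ii), a subsequence converges strongly, and almost everywhere, to a critical point $v=v_{n,k}$ of $I_k$ on $W_0^{1,p}(\Omega_k)$. Its energy lies in the same interval.

Testing with $v^-$ gives $v\ge0$. Moser iteration, which uses only (3.1) and (G), shows that $v$ is bounded. Hence $v\in C^{1,\alpha}(\overline{\Omega_k})$ by [Lb]. The equation is then uniformly elliptic, and Schauder theory gives $v\in C^\infty(\overline{\Omega_k})$.

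We check that $v$ has index at most one. Otherwise $Q_v$ is negative definite on a plane, which by $C^1$ density we may take inside some $X_{j_0}$. For $j\ge j_0$ this plane contains a unit vector $\phi_j$ with $Q_{z_j}(\phi_j)\ge0$. Along a subsequence, $\phi_j\to\phi\ne0$. The matrices $\mathsf M$ associated with $z_j$ converge in $L^1$, and $h_k'$ is bounded below. Fatou's lemma gives $Q_v(\phi)\ge0$, a contradiction.

Thus $v_{n,k}$ satisfies (2.3). By (4.2), these solutions are bounded in $X$ as $k\to\infty$. By Lemma 8, a subsequence converges strongly to a critical point $v_n$ of $J_n$. Passing to the limit gives (4.1).

**Step 3: the dichotomy.** Suppose first that $m_n$ is bounded along a subsequence. Then $F_n=F$ on $[0,Cm_n]$ for large $n$ in this subsequence, so (4.1) bounds $v_n$ in $X$. By Lemma 8, a further subsequence converges to a critical point $u$ of $J$ with $J(u)\ge b$.

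Otherwise $m_n\to\infty$. Each $v_n$ is bounded and nonnegative, and
$$-\Delta_pv_n=\omega f_n(v_n)\ge\omega f(v_n)\ge-C.$$
Let $K'=\operatorname{supp}u_0\cup\operatorname{supp}u_1$. The weak Harnack inequality (3.12), applied along chains of balls in $\Omega$, gives
$$\|v_n\|_{L^\sigma(K)}\le C\Big(1+\inf_{K'}v_n\Big)$$
with $C$ independent of $n$. Hence $\inf_{K'}v_n\to\infty$. For large $n$, Lemma 7 applies with $\bar u=v_n$. ∎

### 4.3. Proof of Corollary 2

(a) Choose $\rho$ with $0<2\rho<\|u_1-u_0\|$ such that $J(u)\ge J(u_0)$ whenever $\|u-u_0\|\le2\rho$. If the infimum of $J$ on the sphere $\|u-u_0\|=\rho$ exceeds $J(u_0)$, apply Theorem 1.

Otherwise take $v_j$ on this sphere with $J(v_j)\to J(u_0)$ and $v_j\rightharpoonup v$. The potential term is weakly continuous, so $J(u_0)\le J(v)\le\lim J(v_j)=J(u_0)$. It follows that $\|v_j\|\to\|v\|$, so $v_j\to v$ strongly. Thus $v$ lies on the sphere and is a second local minimizer.

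(b) The condition at zero, together with (G) and the embeddings used in Lemma 8, gives $J(u)\ge c\|u\|^p-o(\|u\|^p)$ as $u\to0$, with $c>0$. So $0$ is a local minimizer. If $\phi_1>0$ is a first eigenfunction, the condition at infinity gives $J(t\phi_1)\to-\infty$. Apply (a).

In the setting of the Conjecture, (1.1) implies the hypotheses of (b). The solution is classical by elliptic regularity and positive by the strong maximum principle. ∎

## 5. Proof of Theorem 3

### (a) Failure of a priori bounds

Let $\ell=\frac{N+2}{N-2}$ and fix $1<q<\ell$. Consider locally Lipschitz functions $f\ge0$ with $f(s)=(s^+/2)^q$ for $s\le2$. Let $u_M(r)$ be the radial solution of $-\Delta u=f(u)$ with $u_M(0)=M$. It is global and nonincreasing, depends continuously on $M$, and depends only on the values of $f$ on $(-\infty,M]$.

*Claim 1. If $f(s)=cs^q$ for large $s$, with $c>0$, then $u_M(1)<0$ for large $M$.*

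The functions $M^{-1}u_M(M^{-(q-1)/2}r)$ converge locally uniformly to the radial solution of $-\Delta v=c(v^+)^q$ with $v(0)=1$. This solution changes sign because $q<\ell$. The claim follows.

*Claim 2. If $f(s)=c(s-1)^\ell$ for $s\ge s_0>2$, with $c>0$, then $u_M(1)>0$ for large $M$.*

Up to the radius $r_M$ at which $u_M=s_0$, we have
$$u_M(r)=1+(M-1)\Big(1+\frac{r^2}{t^2}\Big)^{-(N-2)/2},\qquad t^2=\frac{N(N-2)}{c\,(M-1)^{4/(N-2)}}.$$
Hence $r_M\to0$ and $r_M/t\to\infty$ as $M\to\infty$. The function $z=u_M+ru_M'/(N-2)$ satisfies
$$z'=-\frac{rf(u_M)}{N-2},\qquad(r^{N-2}u_M)'=(N-2)r^{N-3}z,\qquad z(r_M)=1+\frac{s_0-1}{1+r_M^2/t^2}\to1.$$
For large $M$ and $r\ge r_M$ we therefore have $z\le\frac32$, and so $u_M(r)\le s_0(r_M/r)^{N-2}+\frac32$. In particular $u_M\le2$ and $f(u_M)\le1$ for $r\ge(2s_0)^{1/(N-2)}r_M$. Integrating $z'$ gives
$$u_M(1)\ge z(1)\ge1-O(r_M^2)-\frac1{2(N-2)}>0.$$

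*Construction of $f$.* Start with $f(s)=(s^+/2)^q$ and choose $M_1>2$ with $u_{M_1}(1)<0$. Given $M_j$, redefine $f$ on $[M_j,\infty)$, keeping it continuous, as a multiple of $(s-1)^\ell$ if $j$ is odd and as a multiple of $s^q$ if $j$ is even. By the two claims, we can choose $M_{j+1}>2M_j$ so that $u_{M_{j+1}}(1)$ and $u_{M_j}(1)$ have opposite signs. For even $j$, take $M_{j+1}$ so large that also $f(M_{j+1})\le(M_{j+1}-1)^\ell/j$. Later changes to $f$ do not affect the solutions already chosen.

For the resulting $f$, the quotient $f(s)/s^q$ is nondecreasing on $(0,\infty)$. The quotient $f(s)/(s-1)^\ell$ is nonincreasing for $s\ge2$ and tends to zero. So $f$ has the stated properties. By the intermediate value theorem, each interval $(M_j,M_{j+1})$ contains an $M$ with $u_M(1)=0$. These are positive solutions in the unit ball with unbounded maxima. ∎

### (b) Failure of existence

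Let $\alpha=2/(q-1)$, so that $0<\alpha<N-2$. For $s>0$ define
$$f_1(x,s)=\alpha Ns^q-\alpha(\alpha+2)\min\{s^q,\ |x|^2s^{2q-1}\},$$
$$f_2(s,t)=\alpha Ns^q-\alpha(\alpha+2)\min\Big\{s^q,\ \frac{t^2}{\alpha^2s}\Big\},$$
and let both vanish at $s=0$. Then
$$\alpha(N-2-\alpha)s^q\le f_i\le\alpha Ns^q.$$
Both functions are locally Lipschitz. For $f_2$, note that $t^2/s$ has locally bounded derivatives on the region $t^2\le\alpha^2s^{q+1}$. Also, $f_1$ is radial in $x$ and nonincreasing in $|x|$.

A positive weak solution of either Dirichlet problem is classical, because $q$ is subcritical. It is radial by the moving plane method [GNN, BN].

For $c>0$, let $v_c(r)=(c+r^2)^{-\alpha/2}$. Direct calculation gives
$$v_c'=-\alpha rv_c^q,\qquad r^2v_c^{q-1}<1,\qquad-\Delta v_c=\alpha Nv_c^q-\alpha(\alpha+2)r^2v_c^{2q-1}.$$
Thus $v_c$ solves both equations. As $c$ varies, $v_c(0)$ takes every positive value. By uniqueness for the radial initial value problem, a positive solution must coincide with some $v_c$. But $v_c(1)>0$, which contradicts the boundary condition. ∎

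## References

[AC] C. Azizieh, Ph. Clément, A priori estimates and continuation methods for positive solutions of $p$-Laplace equations, *J. Differential Equations* 179 (2002).

[AR] A. Ambrosetti, P. H. Rabinowitz, Dual variational methods in critical point theory and applications, *J. Funct. Anal.* 14 (1973).

[BEFZ] H. Bueno, G. Ercole, W. M. Ferreira, A. Zumpano, Positive solutions for the $p$-Laplacian with dependence on the gradient, arXiv:1011.4069.

[BL] A. Bahri, P.-L. Lions, Solutions of superlinear elliptic equations and their Morse indices, *Comm. Pure Appl. Math.* 45 (1992).

[BN] H. Berestycki, L. Nirenberg, On the method of moving planes and the sliding method, *Bol. Soc. Brasil. Mat.* 22 (1991).

[CFRS] X. Cabré, A. Figalli, X. Ros-Oton, J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, *Acta Math.* 224 (2020).

[CM] D. G. Costa, C. A. Magalhães, Variational elliptic problems which are nonquadratic at infinity, *Nonlinear Anal.* 23 (1994).

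[CMS] X. Cabré, P. Miraglio, M. Sanchón, Optimal regularity of stable solutions to nonlinear equations involving the $p$-Laplacian, arXiv:2006.01445.

[CP] A. Castro, R. Pardo, A priori bounds for positive solutions of subcritical elliptic equations, *Rev. Mat. Complut.* 28 (2015).

[CuP] M. Cuesta, R. Pardo, A $p$-Laplacian problem with slightly subcritical regularly varying nonlinearity, arXiv:2610.38596.

[DP] L. Damascelli, R. Pardo, A priori estimates for some elliptic equations involving the $p$-Laplacian, *Nonlinear Anal. Real World Appl.* 41 (2018).

[FLN] D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, A priori estimates and existence of positive solutions of semilinear elliptic equations, *J. Math. Pures Appl.* 61 (1982), 41–63.

[FY] D. G. de Figueiredo, J. Yang, On a semilinear elliptic problem without (PS) condition, *J. Differential Equations* 187 (2003).

[FZ] A. Figalli, Y. R.-Y. Zhang, Uniform boundedness for finite Morse index solutions to supercritical semilinear elliptic equations, arXiv:2106.10959.

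[Gh] N. Ghoussoub, *Duality and Perturbation Methods in Critical Point Theory*, Cambridge University Press, 1993.

[GNN] B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry and related properties via the maximum principle, *Comm. Math. Phys.* 68 (1979).

[GS] B. Gidas, J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, *Comm. Partial Differential Equations* 6 (1981).

[GV] M. Guedda, L. Véron, Quasilinear elliptic equations involving critical Sobolev exponents, *Nonlinear Anal.* 13 (1989).

[H] A. Harrabi, Ambrosetti–Rabinowitz theorems revisited, arXiv:1310.7743.

[J] L. Jeanjean, On the existence of bounded Palais–Smale sequences and application to a Landesman–Lazer-type problem set on $\mathbb R^N$, *Proc. Roy. Soc. Edinburgh A* 129 (1999).

[L] P.-L. Lions, On the existence of positive solutions of semilinear elliptic equations, *SIAM Rev.* 24 (1982).

[Lb] G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, *Nonlinear Anal.* 12 (1988).

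[LS] A. C. Lazer, S. Solimini, Nontrivial solutions of operator equations and Morse indices of critical points of min-max type, *Nonlinear Anal.* 12 (1988).

[MS] O. H. Miyagaki, M. A. S. Souto, Superlinear problems without Ambrosetti and Rabinowitz growth condition, *J. Differential Equations* 245 (2008).

[R] D. Ruiz, A priori estimates and existence of positive solutions for strongly nonlinear problems, *J. Differential Equations* 199 (2004).

[StZ] P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, *Arch. Rational Mech. Anal.* 141 (1998).

[SZ] M. Schechter, W. Zou, Superlinear problems, *Pacific J. Math.* 214 (2004).

[T] N. S. Trudinger, On Harnack type inequalities and their application to quasilinear elliptic equations, *Comm. Pure Appl. Math.* 20 (1967).

[Va] J. L. Vázquez, A strong maximum principle for some quasilinear elliptic equations, *Appl. Math. Optim.* 12 (1984).

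[Ve] G. Verchota, Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains, *J. Funct. Anal.* 59 (1984).
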